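\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{rems}[teo]{Remarks}
\newenvironment{pf}{\noindent{\bf Proof.}}{\hfill$\Box$\medskip}

\newcommand{\Cbb}{{\mathbb C}}
\newcommand{\Zbb}{{\mathbb Z}}
\newcommand{\Nbb}{{\mathbb N}}
\newcommand{\Pbb}{{\mathbb P}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Dcal}{{\mathcal D}}
\newcommand{\Lcal}{{\mathcal L}}
\newcommand{\Mcal}{{\mathcal M}}
\newcommand{\Ocal}{{\mathcal O}}
\newcommand{\Tcal}{{\mathcal T}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\Der}{\operatorname{Der}}
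\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}

\title{Classification of homogeneous spaces of complexity one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We classify, up to conjugacy, all closed subgroups of complexity one of a complex connected reductive group $G$. More generally, we classify the $G$-varieties of complexity one up to equivariant birational isomorphism. The answer extends Luna's classification of spherical homogeneous spaces. A simple spherical root may now carry a differential form on the projective line and a one-parameter family of colors, and Luna's axioms keep their shape.

The proof regards an action as a deformation of a horospherical one, and shows that the axioms force all obstructions to vanish.
\end{abstract}

\section*{Introduction}

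Let $G$ be a complex connected reductive group and $X$ a $G$-variety. The \emph{complexity} of $X$ is the codimension of a general orbit of a Borel subgroup. Since Luna and Vust \cite{LV}, the classification of $G$-varieties is divided into two problems: to find the equivariant birational classes, and to describe the normal varieties in a given class. The second problem has a combinatorial solution in complexity zero \cite{LV} and in complexity one (Timashev \cite{Ti1}).

In complexity zero, the first problem is the classification of spherical homogeneous spaces. Luna formulated the answer and proved it in type $A$ \cite{Lu}. Uniqueness in general is due to Losev \cite{Lo}, and existence to Bravi and Pezzini \cite{BP} and to Cupit-Foutou \cite{CF}.

In complexity one there are two cases. If the general orbits have codimension one, they are spherical, and the birational classes were described by Langlois \cite{La}. Otherwise there is a dense orbit $G/H$, and one has to classify the subgroups $H$. The reductive ones were studied by Panyushev \cite{Pa} and by Arzhantsev and Chuvashova \cite{AC}, who listed their Lie algebras. To our knowledge, the problem has remained open for arbitrary $H$.

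We solve it here. We attach to a variety of complexity one a \emph{Luna datum over a curve}, and prove that this gives a bijection between birational classes and data (Theorem \ref{main}). For homogeneous spaces the curve is $\Pbb^1$, and a datum amounts to finitely many points of $\Pbb^1$ together with finitely many integers.

The local structure theorem reduces an action of $G$ to a solution of a graded Maurer--Cartan equation, whose zero solution is horospherical. The first order terms of a solution give the spherical roots. For the existence theorem, we show that the obstruction in a given degree has no pole along the colors attached to simple spherical roots. It therefore vanishes when it is a section of a line bundle of negative degree. The Borel--Weil--Bott theorem confines the remaining degrees to small subdiagrams, where they reduce to the spherical case. The existence theorem for spherical spaces is thus an input to our proof.

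The study of $G$-varieties as deformations of horospherical ones is due to Alexeev and Brion \cite{AB}. Tangent spaces to their moduli schemes were computed by Jansou \cite{Ja} and by Avdeev and Cupit-Foutou \cite{ACF}, among others, and obstructions were used for the spherical existence theorem in \cite{CF}. Our equation extends Brion's description of a spherical subalgebra as a graph \cite{Br}, and our slices are those of Knop \cite{Kn1}. From \cite{Ja} we use a list of weights and a computation of cohomology.

\section{Luna data over a curve}

\subsection{Notation and main result}

Varieties are irreducible and defined over $\Cbb$. We fix a Borel subgroup $B$ of $G$ and a maximal torus $T\subset B$, and denote by $S$ the set of simple roots, numbered as in \cite{Bou}. We fix a nondegenerate invariant form $\kappa$ on $\fg$ which induces a scalar product $(\,,)$ on characters. For each positive root $\delta$ we choose an $\mathfrak{sl}_2$-triple $(e_\delta,\delta^\vee,f_\delta)$.

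Let $X$ be a $G$-variety, which we may assume smooth. A \emph{color} is a $B$-stable prime divisor that is not $G$-stable. A simple root $\alpha$ \emph{moves} it if it is not stable under the minimal parabolic subgroup attached to $\alpha$. We denote by $S^p(X)$ the set of simple roots that move no color, and by $A(X)$ the algebra spanned by the $B$-eigenvectors in $\Cbb(X)$, graded by their weights.

In complexity at most one, $A(X)$ is a \emph{graded field} in the following sense. It is a domain $A=\bigoplus_{\chi\in\Xi}A_\chi$, where $\Xi$ is a group of characters of $T$, each $A_\chi$ is a line over $A_0$, and $A_0=\Cbb(C)$ with $C$ a point or a smooth projective curve.

A \emph{valuation} of $A$ is a homomorphism $v$ from the group of nonzero homogeneous elements to $\Zbb$, whose restriction to $A_0^\times$ is either zero or $h\operatorname{ord}_x$, with $x\in C$ and $h\geq1$. In the first case $v$ is \emph{central}, and we view it as a linear form on $\Xi$. In the second case $v$ \emph{lies over} $x$. Let $\Omega$ be the space of rational differentials on $C$. For a nonzero $\omega\in A_\chi\otimes_{A_0}\Omega$ we put
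$$v(\omega):=v(a),\qquad\text{where }\omega=a\,\frac{ds}{s}.$$
Here $s$ is a local parameter at $x$ if $v$ lies over $x$, and any nonconstant function if $v$ is central.

Fix $S^p\subset S$. The \emph{nodes} of an element of $\Nbb S$ are the roots of its support that are not in $S^p$. We say that $\sigma$ \emph{belongs to the table} if it is orthogonal to $S^p$ and has one of the following forms.
\begin{center}
\begin{tabular}{rlll}
 & support & $\sigma$ & nodes\\ \hline
1 & $A_1$ & $2\alpha_1$ & $\alpha_1$\\
2 & $A_1\times A_1$ & $\alpha_1+\alpha_1'$ & $\alpha_1,\alpha_1'$\\
3 & $A_n$, $n\geq2$ & $\alpha_1+\dots+\alpha_n$ & $\alpha_1,\alpha_n$\\
4 & $B_n$, $n\geq2$ & $\alpha_1+\dots+\alpha_n$ & $\alpha_1,\alpha_n$\\
5 & $B_n$, $n\geq2$ & $2\alpha_1+\dots+2\alpha_n$ & $\alpha_1$\\
6 & $B_3$ & $\alpha_1+2\alpha_2+3\alpha_3$ & $\alpha_3$\\
7 & $C_n$, $n\geq3$ & $\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n$ & $\alpha_2$, and possibly $\alpha_1$\\
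8 & $D_n$, $n\geq3$ & $2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$ & $\alpha_1$\\
9 & $F_4$ & $\alpha_1+2\alpha_2+3\alpha_3+2\alpha_4$ & $\alpha_4$\\
10 & $G_2$ & $4\alpha_1+2\alpha_2$ & $\alpha_1$\\
11 & $G_2$ & $\alpha_1+\alpha_2$ & $\alpha_1,\alpha_2$
\end{tabular}
\end{center}
These are the non-simple spherical roots given by Akhiezer's classification \cite{Ak}, normalized as in \cite{Kn2,Lo}.

A \emph{datum} consists of a graded field $A$, a set $S^p\subset S$ orthogonal to $\Xi$, a finite set $\Sigma\subset\Xi$, a nonzero element $\omega_\sigma$ given up to a constant factor for each $\sigma\in\Sigma$, and a set $\Dcal(\alpha)$ of valuations for each $\alpha\in\Sigma\cap S$. Each element of $\Sigma$ must be of one of the following three types.
\begin{itemize}
\item[(D1)] An element $\sigma$ of the table, with $\omega_\sigma\in A_\sigma$. In row 1 we require $\pair{\Xi}{\alpha_1}\subset2\Zbb$. In row 2 we require that the coroots of the two nodes agree on $\Xi$.
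\item[(D2)] A \emph{vertical} simple root $\alpha$. Here $\omega_\alpha\in A_\alpha$, and $\Dcal(\alpha)$ consists of two distinct central valuations $v^\pm$, with $v^\pm(\omega_\alpha)=1$ and $v^++v^-=\alpha^\vee$ on $\Xi$.
\item[(D3)] A \emph{horizontal} simple root $\alpha$. Here $\omega_\alpha\in A_\alpha\otimes\Omega$, and $\Dcal(\alpha)$ consists of one valuation $v_x$ over each $x\in C$, with $v_x(\omega_\alpha)=1$. Write $v_x=h_x\operatorname{ord}_x$ on $A_0$. The $h_x$ are the ramification indices of a Galois covering $\Pbb^1\to C$, of degree $n$ say. For every nonzero $a\in A_\chi$, almost all $v_x(a)$ vanish and
$$\sum_{x\in C}\frac{n}{h_x}\,v_x(a)=\pair{\chi}{\alpha}.$$
\end{itemize}
Writing $\Dcal$ for the union of the $\Dcal(\alpha)$, we impose one compatibility condition.
\begin{itemize}
\item[(D4)] If $v\in\Dcal$, $\sigma\in\Sigma$ and $v(\omega_\sigma)>0$, then $\sigma$ is simple and $v\in\Dcal(\sigma)$.
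\end{itemize}
An isomorphism between data with the same $\Xi$, $S^p$ and $\Sigma$ is an isomorphism of graded $\Cbb$-algebras that respects the lines $\Cbb\omega_\sigma$ and the sets $\Dcal(\alpha)$.

In Section 2 we attach a datum to $X$. In it $A=A(X)$, $S^p=S^p(X)$, and $\Dcal(\alpha)$ is the set of valuations of the colors moved by $\alpha$.

\begin{teo}\label{main}
This construction is a bijection from the equivariant birational classes of $G$-varieties of complexity one onto the isomorphism classes of data in which $C$ is a curve.

A variety has a dense orbit if and only if its datum has a horizontal root. Thus the conjugacy classes of closed subgroups $H\subset G$ such that $G/H$ has complexity one correspond bijectively to the isomorphism classes of data having a horizontal root.
\end{teo}

\begin{rems}
(1) If there is a horizontal root, then $C\simeq\Pbb^1$. Its indices $h_x>1$, if any, are $(m,m)$, $(2,2,m)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. Once $A$ is identified with $\Cbb(C)[\Xi]$, each $v_x$ is given by $h_x$ and an element of $\Hom(\Xi,\Zbb)$, which is zero for almost all $x$, and each $\omega_\sigma$ is given by a divisor on $\Pbb^1$.

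(2) For example, take $\Xi=\Zbb S$ and $\Sigma=S$, with all roots horizontal and all coverings trivial. For $v_x\in\Dcal(\alpha)$ put $m_{\alpha\beta}(x)=1-v_x(\omega_\beta)$. A datum is then a family of effective divisors $m_{\alpha\beta}$ on $\Pbb^1$, of degrees $2-\pair{\beta}{\alpha}$, such that $m_{\alpha\beta}(x)=0$ implies $m_{\alpha\eta}(x)=m_{\beta\eta}(x)$ for all $\eta\in S$. For $G=\mathrm{PGL}_2^r$ with $r\geq3$, distinct points $x_1,\dots,x_r$ give the solution $m_{ij}=x_i+x_j$ ($i\neq j$), which has $r-3$ moduli.
\end{rems}

\subsection{First properties of data}

The following consequence of (D2) and (D3) will be our source of vanishing statements.

\begin{lem}\label{degree}
Let $\alpha\in\Sigma\cap S$, and let $a\in A_\chi$ be nonzero with $v(a)\geq0$ for all $v\in\Dcal(\alpha)$. Then $\pair{\chi}{\alpha}\geq0$, with equality only if all these $v(a)$ vanish.
\end{lem}

We also record some features of the table. The support of $\sigma$ consists of its nodes and of the components of $S^p$ adjacent to them. Hence the nodes determine $\sigma$. Call a node $\alpha$ \emph{positive} if $(\sigma,\alpha)>0$. The nodes that are not positive are the short roots $\alpha_n$ in row 4 and $\alpha_1$ in row 7, where $\pair{\sigma}{\alpha}=0$, and $\alpha_1$ in row 11, where $\pair{\sigma}{\alpha}=-1$. For $\alpha\notin S^p$, let $J_\alpha$ be the component of $S^p\cup\{\alpha\}$ containing $\alpha$.

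\begin{lem}\label{obtuse}
(a) Let $\sigma\neq\tau$ be elements of $\Xi$ that belong to the table and satisfy the conditions of (D1) on $\Xi$. Then $(\sigma,\tau)\leq0$.

(b) In a datum, distinct elements of $\Sigma$ have nonpositive scalar product. Hence $\Sigma$ is linearly independent.

(c) An element of $\Nbb\Sigma\setminus\Sigma$ that belongs to the table is of the form $\alpha+\beta$, with $\alpha,\beta\in\Sigma\cap S$ possibly equal.
\end{lem}

\begin{pf}
(a) Suppose $(\sigma,\tau)>0$. Say that $\sigma$ is of the first kind if it has one node or is in row 2. As a linear form on $\Xi$, it is then a positive multiple of each of its nodes. If $\tau$ is not of the first kind and $\alpha$ is a positive node of $\tau$, then $\pair{\tau}{\alpha}=1$, and $J_\alpha$ has type $A$ or $C$ with first vertex $\alpha$.

Let $\sigma$ be of the first kind. All its nodes are then positive nodes of $\tau$. If $\tau$ is also of the first kind, the two are proportional, hence equal. Otherwise, row 1 for $\sigma$ is excluded by parity. Row 2 is excluded because two orthogonal positive nodes of $\tau$ are adjacent to $S^p$. The other rows are excluded by the type of $J_\alpha$.

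If neither is of the first kind, they have exactly one common node $\alpha$, which is positive for both. Let $\alpha'$ be the other node of $\sigma$. If $J_\alpha$ had type $C_m$ with $m\geq2$, then $\alpha$ would be a branch vertex of a diagram with a double bond. So $J_\alpha$ has type $A$, and $(\sigma,\tau)=(\alpha,\tau)+(\alpha',\tau)\leq\frac12(\alpha,\alpha)-\frac12(\alpha,\alpha)=0$.

(b) If $\alpha$ is simple and $\sigma$ is not, apply (D4) and Lemma \ref{degree} to $\omega_\sigma^{-1}$. The other cases are (a) or are clear.

(c) This is clear in rows 1 and 2. For $\gamma$ in another row, choose $\tau\in\Sigma$ with $(\gamma,\tau)>0$. By (a), $\tau$ is simple. So $\gamma$ has a positive node orthogonal to $S^p$, and the table shows that $\gamma$ has height two.
\end{pf}

\section{The datum of a variety}

In this section $C$ is a point or a curve. We construct the datum of a variety and show that it determines the birational class.

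\subsection{Deformations of the horospherical action}

Fix $A$ and $S^p$. Let $P=LU_P\supset B$ be the parabolic subgroup attached to $S^p$, let $\fn$ be the Lie algebra of $U_P$, and let $\fn^-$ be its opposite. The group $P$ acts on
$$\Acal:=\Cbb[U_P]\otimes A,$$
with $U_P$ acting by left translation, and $L$ by conjugation on $U_P$ and through the grading on $A$. Let $\epsilon:\Acal\to A$ be the evaluation at $1$.

The local structure theorem (\cite{BLV}, \cite[\S2]{Kn1}, \cite[\S4]{Ti2}) states that $S^p(X)$ is orthogonal to the weights of $A(X)$, and that $\Cbb(X)$ is $P$-isomorphic, over $A=A(X)$, to the fraction field of $\Acal$. We call such an isomorphism a \emph{slice}. It remains to describe the action of $\fn^-$.

Let $V$ be a vector space with a linear map $\iota:\fl\to V$ vanishing on $[\fl,\fl]$. We also apply $\iota$ to characters, by means of $\kappa$. Put $\Tcal(V)=V\oplus\fn$. Let $\pr:\fg\to\Tcal(V)$ be zero on $\fn^-$, equal to $\iota$ on $\fl$, and the identity on $\fn$. The group $L$ acts on $\Tcal(V)$, trivially on $V$, and $\xi\in\fn^-$ acts by $\xi\cdot(v+n)=\pr[\xi,n]$. We denote by $C^i(V)_\gamma$ the space of $[L,L]$-invariant cochains $\bigwedge^i\fn^-\to\Tcal(V)$ of $T$-weight $\gamma$, and by $H^i(V)_\gamma$ the cohomology of this complex.

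Unless otherwise stated we take $V=\Hom(\Xi,\Cbb)\oplus\Cbb\partial$, so that $\Der A=A\otimes V$. Here a linear form acts on $A_\chi$ by its value at $\chi$. The derivation $\partial$ preserves the grading and is nonzero on $A_0$; it is omitted if $C$ is a point. The map $\iota$ is the action of $\fl$ on $A$. We put $C^i_\gamma=A_{-\gamma}\otimes C^i(V)_\gamma$ and call $\gamma$ the \emph{degree}. Only finitely many degrees occur.

The derivations $\Acal\to A$ along $\epsilon$ form the module $A\otimes\Tcal(V)$. Let $\rho:\fg\to\Der\Acal$ be a $P$-equivariant linear map that extends the action of $\fp$. By translation under $U_P$, giving $\rho$ amounts to giving the $L$-equivariant map
$$\mu:=\epsilon\rho|_{\fn^-}=D+c\ \in\ \bigoplus_\gamma C^1_\gamma,\qquad D(\xi)\in\Der A,\quad c(\xi)\in A\otimes\fn .$$
The curvature $[\rho\xi,\rho\xi']-\rho[\xi,\xi']$ is $P$-equivariant and vanishes when $\xi\in\fp$. So $\rho$ is an action of $\fg$ if and only if the composite $F\in\bigoplus C^2_\gamma$ of the curvature with $\epsilon$ is zero. Put $\theta(\xi)=\xi-c(\xi)\in A\otimes\fg$. Since $\epsilon\rho(\theta\xi)=D(\xi)\epsilon$, we have
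\begin{equation}\label{MC}
F(\xi,\xi')=[D(\xi),D(\xi')]-\epsilon\rho\Big([\theta\xi,\theta\xi']+D(\xi)(\theta\xi')-D(\xi')(\theta\xi)\Big).
\end{equation}
Thus $\mu=0$ is a solution, the horospherical one. In general, $F_\gamma$ is $d\mu_\gamma$ plus terms involving at least two components of $\mu$, whose degrees add up to $\gamma$.

Two slices differ by a right translation by $\exp w$, where $w\in(A\otimes\fn)^L=\bigoplus_{\gamma\neq0}C^0_\gamma$. To compute the effect of this \emph{change of slice}, consider the $A$-submodule of $\Der A\ltimes(A\otimes\fg)$ spanned by the $D(\xi)+\theta(\xi)$ for $\xi\in\fn^-$ and the $\iota(l)+l$ for $l\in\fl$. It is replaced by its conjugate under $\exp w$. If $w$ has degree $\gamma$, then $dw$ is added to $\mu_\gamma$, and the other changes occur in degrees of greater height. Note that $w\neq0$ implies $dw\neq0$, because $\iota(\gamma)\neq0$ for $0\neq\gamma\in\Xi$.

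Suppose the degrees of $\mu$ lie in a submonoid $\Mcal$ of $\Nbb S$. For $\gamma,\gamma'\in\Mcal$, write $\gamma'\prec\gamma$ if $\gamma-\gamma'\in\Mcal\setminus\{0\}$. If $F_{\gamma'}=0$ for all $\gamma'\prec\gamma$, the Jacobi identity shows that $F_\gamma$ is a cocycle. Its class
$$o_\gamma\in A_{-\gamma}\otimes H^2(V)_\gamma$$
depends only on the $\mu_{\gamma'}$ with $\gamma'\prec\gamma$. It vanishes exactly when $\mu_\gamma$ can be chosen so that $F_\gamma=0$. It is not affected by a change of slice with degrees in $\Mcal$, since such a change conjugates the curvature.

Now let $\mu$ be a solution of $F=0$, and let $\Mcal(\mu)$ be the monoid generated by the degrees of its nonzero components. If $\gamma$ is indecomposable in $\Mcal(\mu)$, then $\mu_\gamma$ is a cocycle. We call $\mu$ \emph{reduced} if none of these cocycles is a coboundary.

\begin{lem}\label{reduced}
Every solution becomes reduced after a change of slice. A change of slice between reduced solutions has its degrees in $\Mcal(\mu)$. It preserves $\Mcal(\mu)$ and the classes of the $\mu_\gamma$ for indecomposable $\gamma$.
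\end{lem}

\begin{pf}
For the first assertion, remove the offending coboundaries in order of increasing height. Let $\exp w$ carry $\mu$ to $\mu'$, both reduced. Suppose that $w_\gamma\neq0$ for some $\gamma\notin\Mcal(\mu)$, and take $\gamma$ of least height. The degrees of $\mu'$ of smaller height lie in $\Mcal(\mu)$, and $\mu'_\gamma=dw_\gamma\neq0$. So $\mu'$ is not reduced, a contradiction. The last assertion follows by symmetry.
\end{pf}

We define $\Sigma$, for the variety $X$, as the set of indecomposable elements of $\Mcal(\mu)$, where $\mu$ is a reduced solution given by a slice of $X$.

\subsection{Computation of the tangent space}

For a cochain $D+c$ and $\xi,\xi'\in\fn^-$, put
$$c(\xi,\xi')=\kappa(\xi',c(\xi)),\qquad b(\xi,\xi')=c(\xi,\xi')+c(\xi',\xi).$$
For a coboundary $dw$ we have $c(\xi,\xi')=\kappa([\xi',\xi],w)$, hence $b=0$.

\begin{prop}\label{H1}
Let $(V,\iota)$ be arbitrary, and let $\gamma\notin S$ satisfy $\iota(\gamma)\neq0$ and $H^1(V)_\gamma\neq0$. Then $\gamma$ belongs to the table. In row 2, the images of the two nodes under $\iota$ are linearly dependent. For each node $\alpha$, the number $b(f_\alpha,f_{\gamma-\alpha})$ determines the class of a cocycle.
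\end{prop}

\begin{pf}
Let $D+c$ be a cocycle of weight $\gamma$. The component in $V$ of the cocycle condition reads
\begin{equation}\label{torus}
c(f_\delta,f_\eta)\,\iota(\eta)-c(f_\eta,f_\delta)\,\iota(\delta)=D([f_\delta,f_\eta])
\end{equation}
for roots $\delta,\eta$ of $\fn$ with sum $\gamma$. This gives the assertion on row 2.

Suppose $b=0$. The left side of \eqref{torus} is then $c(f_\delta,f_\eta)\iota(\gamma)$, so $D$ determines $c$. If $D\neq0$, then $\gamma$ is a root and $e_\gamma$ is $[L,L]$-invariant. The simple summands of $\fn/[\fn,\fn]$ are generated by simple root vectors, so $\gamma$ is a sum of two roots of $\fn$. Hence $D(f_\gamma)\in\Cbb\iota(\gamma)$, and the cocycle is a multiple of $de_\gamma$. Thus $b$ determines the class.

Suppose now $b\neq0$. The component in $\fn$ of the cocycle condition can be written
$$b([\xi,\xi'],\xi'')=c(\xi,[\xi',\xi''])+c(\xi',[\xi'',\xi])+c(\xi'',[\xi,\xi']).$$
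So $b$ is an invariant symmetric form on $\fn^-$, and its kernel is an $L$-stable ideal. If this ideal contains $f_\alpha$, it contains every $f_\delta$ with $\alpha$ in the support of $\delta$. For a node $\alpha$ of $\gamma$, this would force $b=0$. Therefore, \emph{for every node $\alpha$, the weight $\gamma-\alpha$ is a root of $\fn$ and $b(f_\alpha,f_{\gamma-\alpha})\neq0$.}

It remains to identify $\gamma$. It is orthogonal to $S^p$, so each component of its support contains a node. A disconnected support therefore gives row 2. If $(\gamma,\alpha)<0$ for a node $\alpha$, then $\pair{\gamma-\alpha}{\alpha}\leq-3$, which gives row 11.

Otherwise $\gamma$ is a dominant weight of an irreducible root system, and is the sum of a simple root and a positive root. Such weights are listed, with all their decompositions, in \cite[\S1.3.1]{Ja}. Apart from the table, the list leaves two possibilities.

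The first is that $\gamma$ is the highest root in a type other than $A$, or is $2\alpha_1+\alpha_2$ in type $A_2$ (up to symmetry) or $G_2$. There is then a single node $\alpha$, with coefficient $2$. The simple $L$-module generated by $f_\alpha$ carries a nonzero $[L,L]$-invariant alternating form. By Schur's lemma it carries no symmetric one, a contradiction.

The second is row 9 with $\alpha_3$ as a further node. Writing roots by their coefficients, we then find
$$b(f_{0001},[f_{0111},f_{1120}])=b([f_{0001},f_{0111}],f_{1120})=0,$$
again a contradiction.
\end{pf}

Hence every $\sigma\in\Sigma\setminus S$ belongs to the table. In row 2 the two coroots are proportional on $\Xi$ and take the value $2$ on $\sigma$, so they agree. We fix a node $\alpha$ of $\sigma$ and define $\omega_\sigma$ by
\begin{equation}\label{omega}
\omega_\sigma^{-1}=b(f_\alpha,f_{\sigma-\alpha})\in A_{-\sigma}.
\end{equation}

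\subsection{The case of one simple root}

Let $\alpha\in S\setminus S^p$, and write $e,f$ for $e_\alpha,f_\alpha$. Put $D_\alpha=D(f)$, and let $\Phi_\alpha\in A_{-2\alpha}$ be the coefficient of $e$ in $c(f)$. We call $(D_\alpha,\Phi_\alpha)$ the \emph{pair} of $\alpha$, and we drop the index in this subsection.

The invariants in $\Acal$ of the unipotent radical of the minimal parabolic subgroup form a ring $A[y]$, with $ey=1$ and $\epsilon(y)=0$. The relation $[e,f]=\alpha^\vee$ gives
\begin{equation}\label{sl2}
fy=\Phi-y^2,\qquad fa=\pair{\chi}{\alpha}\,ya+Da\quad(a\in A_\chi).
\end{equation}
The change of slice $\exp(ue)$, with $u\in A_{-\alpha}$, replaces the pair by the \emph{equivalent} pair
\begin{equation}\label{gauge}
(D-u\alpha^\vee,\ \Phi+Du+u^2).
\end{equation}
It does not change the pair of another simple root $\beta$. It adds $\kappa(e,f)D_\beta u$ to $b_{\alpha\beta}:=b(f_\alpha,f_\beta)$.

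For a variety $X$, the series $\exp(tf)a$ is a rational function of $t$ over $\Cbb(X)$. The action map $\Cbb\times X\to X$ of this one-parameter subgroup is smooth. The preimage of a $B$-stable prime divisor dominates $X$ if and only if $\alpha$ moves that divisor. So the nonzero valuations of the colors moved by $\alpha$ are the nonzero maps
$$a\longmapsto\operatorname{ord}_{t=t_0}\exp(tf)a,$$
with $t_0$ algebraic over $\Cbb(X)$. We denote their set by $\Dcal(\alpha)$, whether or not $\alpha\in\Sigma$. It depends only on the pair.

\begin{lem}\label{rankone}
(a) If $\alpha\notin\Sigma$, the pair is equivalent to a pair $(0,\Phi)$, and $\Dcal(\alpha)$ consists of positive multiples of $\alpha^\vee$. If $\Phi\neq0$, then $\pair{\Xi}{\alpha}\subset2\Zbb$.

(b) If $\alpha\in\Sigma$ and $D(A_0)=0$, there is $\omega\in A_\alpha$ such that $\omega$ and $\Dcal(\alpha)=\{v^+,v^-\}$ satisfy (D2). The pair is equivalent to $(\omega^{-1}v^+,0)$ and to $(-\omega^{-1}v^-,0)$.

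(c) If $D(A_0)\neq0$, define $\omega$ by $ds=D(s)\,\omega$ for $s\in A_0$. Then $\omega$ and $\Dcal(\alpha)$ satisfy (D3).

(d) Conversely, every $(\omega,\Dcal(\alpha))$ satisfying (D2) or (D3) comes in this way from a pair for which all the $\exp(tf)a$ are rational.
\end{lem}

\begin{pf}
Suppose $D(A_0)=0$. Then $Da=k(\chi)a$ for an additive map $k:\Xi\to A_{-\alpha}$. If $\alpha\notin\Xi$ then $k=0$; otherwise we arrange $k(\alpha)=0$ by \eqref{gauge}. Put $\varphi=\sqrt{-\Phi}$ and $y_\pm=y\pm\varphi$. By \eqref{sl2}, $fy_\pm=-y_\pm^2$ and $f(k(\chi))=-(y_++y_-)k(\chi)$. With $Q=(1+ty_+)(1+ty_-)$ we obtain
\begin{equation}\label{flow}
\frac{d}{dt}\log\big(\exp(tf)a\big)=\frac{\pair{\chi}{\alpha}}{2}\,\frac{Q'}{Q}+\frac{k(\chi)}{Q}.
\end{equation}
Rationality means that the poles are simple with integral residues. If $\Phi=0$, it means that $k=0$. If $\Phi\neq0$, it means that the residues
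$$v^\pm(\chi)=\tfrac12\pair{\chi}{\alpha}\pm\frac{k(\chi)}{2\varphi}$$
are integers. This proves (a). If $k\neq0$, then $\varphi\in A_{-\alpha}$. Taking $\omega=1/(2\varphi)$, and $u=\mp\varphi$ in \eqref{gauge}, we get (b) and the vertical case of (d).

Suppose $D(A_0)\neq0$. Let $G_\alpha\supset T$ be the Levi subgroup with simple root $\alpha$. It has no nonconstant invariant in the fraction field of $A[y]$. So this is the function field of a homogeneous space $G_\alpha/H$ of complexity one. The group $H$ acts on the flag variety $\Pbb^1$ of $G_\alpha$ without dense orbit, hence through a finite group $\Gamma$. Then $C=\Pbb^1/\Gamma$, and the colors correspond to the $\Gamma$-orbits. An element of $A_\chi$ is a rational section of a line bundle of degree $\pair{\chi}{\alpha}$ on $\Pbb^1$, which gives the sum formula in (D3). Since $f$ is transversal to each color, we have $v_x(Ds/s)=-1$ for a local parameter $s$ at $x$. This proves (c).

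Finally let $(\omega,\Dcal(\alpha))$ satisfy (D3), and let $\Gamma$ be the group of the covering. The common kernel of $\Xi$ in $T$ is central in $G_\alpha$; let $\bar G$ be the quotient. The $v_x$ extend to valuations of $\tilde A=A\otimes_{A_0}\Cbb(\Pbb^1)$, one over each point of $\Pbb^1$. By the sum formula, applied to a basis of $\Xi$, we can identify $\tilde A$ with $A(\bar G)$ so that these valuations become those of the colors. The two forms $\omega$ then differ by a constant, and we rescale the identification to make them equal.

An automorphism of $\tilde A$ over $\Cbb(\Pbb^1)$ that preserves the grading, these valuations and $\omega$ is given by a character of $\Xi/\Zbb\alpha$. It is therefore a translation by a central element of $\bar G$. It follows that $\Gamma$ acts on $\tilde A$ by right translations. The space $\bar G/\Gamma$ provides the pair.
\end{pf}

This defines $\omega_\alpha$ for $\alpha\in\Sigma\cap S$, and completes the verification of (D1), (D2) and (D3) for $X$. We call the pairs given by (d), and those equivalent to them, \emph{model pairs}. In the vertical case we fix a labelling of $v^\pm$.

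For a valuation $v$, let $\Ocal_v\subset A$ be the ring spanned by the homogeneous elements with $v\geq0$. Its homogeneous units have weights forming a group $\Xi_v$. This group is $\ker v$ if $v$ is central, and has finite index in $\Xi$ otherwise. An element of $A$ is \emph{regular} at $v$ if it lies in $\Ocal_v$, and a derivation is regular if it preserves $\Ocal_v$. This defines regularity for pairs and cochains. A model pair is \emph{logarithmic} at $v$ if
$$v(Da/a)\geq-v(\omega)\ \text{ for all nonzero homogeneous }a,\qquad v(\Phi)\geq-2v(\omega).$$
This is automatic for central $v$, and is preserved by \eqref{gauge} when $v(u)\geq-v(\omega)$.

\begin{lem}\label{gauges}
Let $(\omega,\Dcal(\alpha))$ satisfy (D2) or (D3).

(a) For $v\in\Dcal(\alpha)$ there is a model pair regular at $v$. The others are obtained from it by \eqref{gauge} with $v(u)\geq0$.

(b) Let $\alpha$ be horizontal, let the pair be regular at $v_x$, and let $s$ be a local parameter at $x$. Then the function $(Da/a)/(Ds/s)$ is regular at $x$, with value $v_x(a)/h_x$. The pair is logarithmic at all valuations over $x$.

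(c) For $v_0\in\Dcal(\alpha)$ there is a model pair that is logarithmic at all valuations, is regular at all other elements of $\Dcal(\alpha)$, and becomes regular at $v_0$ after a change with $v_0(u)\geq-1$.

(d) Let $\alpha$ be horizontal. Suppose that a pair satisfies $ds=D(s)\omega$, and is equivalent for each $x$ to a pair regular at $v_x$. Then it is a model pair.
\end{lem}

\begin{pf}
(a) The form $\alpha^\vee$ is nonzero on $\Xi_v$; in the vertical case this is because $v^+\neq v^-$. So $u\alpha^\vee$ is regular only if $u$ is, which gives the second assertion. In the vertical case, the pairs of Lemma \ref{rankone}(b) prove the first assertion, and also (c). In the horizontal case, choose a unit $g$ of weight not orthogonal to $\alpha$, and take the pair with $Dg=0$. Then $y$ is a constant multiple of $fg/g$, so it is regular along the color. We conclude by \eqref{sl2}.

(b) We have $v_x(Ds/s)=-1$. So the function vanishes at $x$ when $a$ is a unit, and so does $\Phi/(Ds/s)^2$. In general, $a^{h_x}s^{-v_x(a)}$ is a unit.

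(c) Let $\alpha$ be horizontal and $v_0=v_{x_0}$. The condition $v_x(u)\geq0$ says that the differential $u\omega$ has no pole at $x$. Any model pair is regular at almost all $v_x$. Since $H^1(\Pbb^1,K(x_0))=0$, where $K$ is the canonical bundle, we can correct it at all $x\neq x_0$ so that it differs from a regular pair at $x_0$ by a $u$ for which $u\omega$ has at most a simple pole. Now apply (b).

(d) Compare the pair with a model pair $(D',\Phi')$. The derivation $D-D'$ kills $A_0$. For $\chi$ orthogonal to $\alpha$, its eigenvalue on $A_\chi$ lies in $A_{-\alpha}$ and is unchanged by \eqref{gauge}. It is therefore regular at all $v_x$, and zero by Lemma \ref{degree}. So we may assume $D=D'$. A change that makes $(D',\Phi')$ regular at $v_x$ then makes $(D,\Phi)$ regular too, as in (a). Hence $\Phi-\Phi'$ is regular at all $v_x$, and is zero.
\end{pf}

\subsection{Compatibility and uniqueness}

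Let $\alpha\in\Sigma\cap S$ and $v\in\Dcal$. If $v\in\Dcal(\alpha)$, we call a model pair of $\alpha$ \emph{admissible} at $v$ when it is regular at $v$. If $v\notin\Dcal(\alpha)$, we call it admissible when $\Phi$ and all the $Da/a$ are regular at $v$. In both cases admissible pairs are regular, and they differ from one another by the changes with $v(u)\geq0$. For a datum they exist, by Lemma \ref{gauges} and (D4).

Fix a datum, with representatives $\omega_\sigma$. A cochain $\mu$ with degrees in $\Nbb\Sigma$ is \emph{adapted} to it if the following hold.
\begin{itemize}
\item[(A1)] For $\sigma\in\Sigma\setminus S$, the component $\mu_\sigma$ is a cocycle satisfying \eqref{omega}.
\item[(A2)] For $\alpha\in\Sigma\cap S$, the pair of $\alpha$ is a model pair.
\item[(A3)] For adjacent $\alpha,\beta\in\Sigma\cap S$ and $v\in\Dcal$, the element $b_{\alpha\beta}$ is regular at $v$ once the pairs of $\alpha$ and $\beta$ have been made admissible at $v$.
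\end{itemize}
Condition (A3) does not depend on the choice of admissible pairs. Changes of slice with degrees in $\Nbb\Sigma$ preserve all three conditions.

\begin{prop}\label{necessity}
The invariants of a variety $X$ satisfy (D4), and its reduced solutions are adapted to its datum.
\end{prop}

\begin{pf}
Let $v\in\Dcal(\alpha)$, with $\alpha\in\Sigma\cap S$, be the valuation of a color $E$. A simple root $\beta\notin\Sigma$ does not move $E$. This follows from Lemma \ref{rankone}(a), because $v(\omega_\alpha)=1$ and $\pair{\alpha}{\beta}\leq0$. A simple root in $\Sigma$ moves at least two colors. So each $\beta\notin S^p$ moves a color $E_\beta\neq E$.

Some positive multiple of $\sum E_\beta$ is the divisor of a section $z$ of a $G$-linearized line bundle. This section is a $P$-eigenvector, whose weight $\lambda$ is positive on the coroots of $S\setminus S^p$. The functions $\xi z/z$, for $\xi\in\fg$, define a $P$-equivariant map from $X\setminus\bigcup E_\beta$ to $\lambda+\fp^\perp\subset\fg^*$. The group $U_P$ acts simply transitively on this affine space. We obtain a slice in which $\Cbb[U_P]$ consists of functions regular along $E$.

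The elements of $\Acal$ that are regular along $E$ form a $U_P$-stable $\Cbb[U_P]$-module. This module is therefore $\Cbb[U_P]\otimes\Ocal_v$. It is stable under $\fg$, so $\mu$ is regular at $v$.

For each $\beta\in S\cap\Xi$, choose a nonzero homogeneous $g$ of weight not orthogonal to $\beta$, and take $g$ to be a unit if $\beta$ moves $E$. In both cases $f_\beta g/g$ is regular along $E$. So a regular change of slice achieves $D_\beta g=0$. If $\beta\notin\Sigma$, we then have $D_\beta=0$. If $\beta$ moves $E$, then $v\in\Dcal(\beta)$ and the pair is admissible.

If $\beta\in\Sigma$ does not move $E$, then all the $D_\beta a/a$ are regular, by \eqref{sl2}. Take for $a$ the function $s$ in the definition of $v(\omega_\beta)$ if $\beta$ is horizontal. If $\beta$ is vertical, take $a$ of weight $\chi$ orthogonal to $\beta$ with $v^+(\chi)\neq0$. We get $v(\omega_\beta)\leq0$, and the pair is again admissible.

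For $\gamma\notin S$, the component of $d$ with values in $\fn$ is injective on $C^0_\gamma$ and has constant coefficients. So the remaining changes of slice in Lemma \ref{reduced} are regular. We arrive at a reduced solution that is regular at $v$ and has admissible pairs. This gives $v(\omega_\sigma)\leq0$ for $\sigma\in\Sigma\setminus S$, and (A3) at $v$.
\end{pf}

\begin{prop}\label{unique}
Let $\mu,\mu'$ be adapted to the same datum, with curvature vanishing in all degrees $\prec\gamma$. After a change of slice with degrees in $\Nbb\Sigma$, they agree in all degrees $\prec\gamma$. Likewise, two adapted solutions differ by a change of slice.
\end{prop}

\begin{pf}
We first make the pairs of all $\alpha\in\Sigma\cap S$ equal, and then proceed by increasing height. In a lowest degree $\gamma'$ where the two differ, $\mu_{\gamma'}-\mu'_{\gamma'}$ is a cocycle. It suffices to show that it is a coboundary.

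For $\gamma'\in\Sigma$ this follows from (A1). Otherwise, by Proposition \ref{H1} and Lemma \ref{obtuse}(c), we need only consider $\gamma'=\alpha+\beta$ with $\alpha,\beta\in\Sigma\cap S$. The case $\alpha=\beta$ is settled by the equality of the pairs. If $\alpha$ and $\beta$ are orthogonal, then $H^1(V)_{\gamma'}=0$, since their coroots are independent on $\Xi$.

Let them be adjacent, with $\alpha$ at least as long as $\beta$. The element $b_{\alpha\beta}-b'_{\alpha\beta}$ of $A_{-\alpha-\beta}$ is invariant under simultaneous changes of slice. By (A3) it is regular at all $v\in\Dcal(\alpha)$. Since $\pair{\alpha+\beta}{\alpha}=1$, it vanishes by Lemma \ref{degree}.
\end{pf}

As $\Sigma$ is linearly independent, the automorphisms of $A$ given by characters of $\Xi$ multiply the $\omega_\sigma$ by arbitrary nonzero constants. So two varieties with isomorphic data have solutions adapted to the same representatives. By Proposition \ref{unique}, their function fields are $\fg$-isomorphic, hence $G$-isomorphic. Thus \emph{in complexity zero or one, the datum determines the birational class.}

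\section{Existence}

\subsection{Preliminaries}

We use the following theorem (\cite{Lu,BP,CF}; see also \cite[\S30.11]{Ti2}). \emph{Every homogeneous spherical datum is that of a spherical homogeneous space.} Such a datum consists of $\Xi$, a set $S^p$ orthogonal to $\Xi$, a linearly independent set $\Sigma'$ of primitive elements of $\Xi$, and a set of colors equipped with linear forms on $\Xi$. The elements of $\Sigma'$ are simple roots, elements of the table, or halves of elements of rows 2, 5, 6, 8 or 10. The conditions of (D1) on $\Xi$ hold, and if $2\alpha\in\Sigma'$ then $\alpha^\vee$ is nonpositive on the rest of $\Sigma'$. There are two colors for each $\alpha\in\Sigma'\cap S$. They satisfy (D2) and (D4), except that their linear forms may coincide. In the homogeneous space they are the colors moved by $\alpha$, and any other simple root moves at most one color.

\begin{prop}\label{spherical}
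Every datum in which $C$ is a point admits an adapted solution.
\end{prop}

\begin{pf}
Consider the finite set $\mathcal E$ of such data with given $\Xi$, $S^p$, $\Sigma\cap S$ and $\Dcal(\alpha)$. In each of them, replace every $\sigma$ by the primitive element of $\Xi$ on its ray. When this replaces $2\alpha$ by $\alpha$, add two colors with linear form $\frac12\alpha^\vee$. In view of Lemma \ref{obtuse}(b), we obtain distinct homogeneous spherical data, hence pairwise non-isomorphic homogeneous spaces.

By Lemma \ref{rankone}, $\Sigma\cap S$ is the set of simple roots that move two colors with distinct nonzero valuations. So the data of these spaces, in our sense, belong to $\mathcal E$. They are distinct by Section 2, and therefore exhaust $\mathcal E$.
\end{pf}

Applying this with $\Sigma=\{\sigma\}$, we obtain for each $\sigma$ of type (D1) a cocycle $c_\sigma\in C^1(\Hom(\Xi,\Cbb))_\sigma$ such that $\omega_\sigma^{-1}c_\sigma$ satisfies (A1).

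From now on $C$ is a curve. We call a datum \emph{large} if it has the following two properties. The group $\Xi$, and each $\Xi_v$ with $v\in\Dcal$, contains a weight positive on all coroots of $S\setminus S^p$. The coroots of any two distinct elements of $\Sigma\cap S$ are linearly independent on each $\Xi_v$.

\begin{lem}\label{large}
Every datum is the restriction of a large datum for a group $G'\times(\Cbb^*)^N$ to the invariants of $(\Cbb^*)^N$. Here $G'$ is a finite covering of $G$, and $S^p$, $\Sigma$ and the $\omega_\sigma$ are unchanged.
\end{lem}

\begin{pf}
Choose $G'$ so that the fundamental weights $\varpi_\alpha$ are characters. For each central $v\in\Dcal$, adjoin to $A$ an invertible variable $z_v$ whose weight is the sum of the $\varpi_\alpha$ with $v\in\Dcal(\alpha)$. Adjoin also an invertible variable of weight $2\sum\varpi_\beta$, the sum being over $\beta\in S\setminus(S^p\cup\Sigma)$. Let one new factor $\Cbb^*$ scale each variable. Extend the valuations by $v(z_v)=1$, and by zero on the variables in all other cases. The axioms are preserved.

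The horizontal coroots vanish on the weights of the new variables. They are independent on $\Xi_v$, because we can correct a homogeneous element by a power of $z_v$ if $v$ is central, and $\Xi_v$ has finite index otherwise. On the weights of the $z_{v'}$ with $v'\neq v$, a vertical coroot $\alpha^\vee$ is the indicator function of $\Dcal(\alpha)\setminus\{v\}$. These sets are nonempty and pairwise distinct. This gives the second property. For the first, start from a weight positive on the horizontal coroots, and add large multiples of the weights of the new variables other than $z_v$.
\end{pf}

An adapted cochain for the large datum restricts to an adapted cochain for the original one.

\begin{lem}\label{adjacent}
For adjacent $\alpha,\beta\in\Sigma\cap S$, one can choose $b_{\alpha\beta}$ so that (A3) holds.
\end{lem}

\begin{pf}
It suffices to prescribe $b_{\alpha\beta}$ for one choice of the two model pairs. Its value for the other choices is then given by the rule following \eqref{gauge}.

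Suppose first that there are $v\in\Dcal(\alpha)$ and $v'\in\Dcal(\beta)$ with $v(\omega_\beta)<0$ and $v'(\omega_\alpha)<0$. Take the pairs that Lemma \ref{gauges}(c) attaches to $v$ and $v'$, and put $b_{\alpha\beta}=0$. Both pairs are admissible at all other elements of $\Dcal$. At $v$, only the pair of $\alpha$ must be changed, by some $u$ with $v(u)\geq-1$. Then $v(D_\beta u)\geq v(u)-v(\omega_\beta)\geq0$, as required. The same argument applies at $v'$.

Otherwise we may assume that $v(\omega_\beta)\geq0$ for all $v\in\Dcal(\alpha)$. Since $\pair{\beta}{\alpha}<0$, both roots are horizontal. Write $v_x$ and $v'_x$ for their valuations, and $h_x$, $n$ for the integers attached to $\alpha$. The element $r=\omega_\alpha/\omega_\beta$ of $A_{\alpha-\beta}$ has $v_x(r)=0$ if $v_x=v'_x$, and $v_x(r)=1$ otherwise. Moreover
$$\sum_x\frac{n}{h_x}v_x(r)=2-\pair{\beta}{\alpha}\geq3 .$$
Let $\Theta$ be the finite set of points where $v_x\neq v'_x$ or $h_x>1$. If it had at most two points, we would have $h_x=n$ at each of them, and the sum would be at most $2$. So $|\Theta|\geq3$.

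Given $x$, take pairs regular at $v_x$ and at $v_x'$ respectively. By Lemma \ref{gauges}(b), they are admissible at every $v\in\Dcal$ over $x$. Consider the quadratic differential $q=b_{\alpha\beta}\,\omega_\alpha\omega_\beta$. If $v=h\operatorname{ord}_x$ on $A_0$, then
$$v(b_{\alpha\beta})=h(\operatorname{ord}_xq+2)-v(\omega_\alpha)-v(\omega_\beta).$$
By (D4) this is nonnegative as soon as $q$ is a section of $K^2(\Theta)$ at $x$. These conditions prescribe finitely many principal parts. They can all be met, because $H^1(\Pbb^1,K^2(\Theta))=0$. At a central $v\in\Dcal$ there is no condition, since $v(\alpha+\beta)\leq0$.
\end{pf}

Adapted cochains therefore exist. The main step is the following.

\begin{prop}\label{flat}
Every datum admits an adapted solution of $F=0$.
\end{prop}

We prove, by induction on $k$ and for all data at once, that there is an adapted $\mu$ whose curvature vanishes in height at most $k$. Let $\gamma\in\Nbb\Sigma$ have height $k+1$.

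If $\gamma\in\Sigma$, or $\gamma=2\alpha$ with $\alpha$ simple, then $F_\gamma=0$. If $\gamma=\alpha+\beta$ with $\alpha,\beta\in\Sigma\cap S$ adjacent, the equation $F_\gamma=0$ simply determines $D(f_\gamma)$ and does not affect $b_{\alpha\beta}$. We exclude these degrees from now on. For any other $\gamma$, adaptedness puts no condition on $\mu_\gamma$, and we must show that $o_\gamma=0$. By Proposition \ref{unique}, this class does not depend on the choice of $\mu$. By Lemma \ref{large}, we may assume that the datum is large.

\subsection{Case where $(\gamma,\alpha)>0$ for some $\alpha\in\Sigma\cap S$}

\begin{lem}\label{regular}
For every $v\in\Dcal$, the class $o_\gamma$ has a representative regular at $v$.
\end{lem}

\begin{pf}
We construct $\mu$ anew, regular at $v$ in all degrees $\prec\gamma$. The lemma will then follow from \eqref{MC}.

Take pairs admissible at $v$. Take $\mu_\sigma=\omega_\sigma^{-1}c_\sigma$ for $\sigma\in\Sigma\setminus S$; this is regular by (D4). For adjacent $\alpha,\beta\in\Sigma\cap S$, take $c(f_\alpha,f_\beta)=c(f_\beta,f_\alpha)=\frac12b_{\alpha\beta}$. This is regular by (A3), and so is the resulting $D(f_{\alpha+\beta})$.

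Let $\gamma'\prec\gamma$ be any other degree, and suppose the lower components are regular. By induction the equation $F_{\gamma'}=0$ has a solution $\mu_{\gamma'}$, and $d\mu_{\gamma'}$ is regular. Choose a homogeneous $\pi$ with $v(\pi)=1$. The reduction of $\Der\Ocal_v$ modulo $\pi$ can be written $(\Ocal_v/\pi)\otimes V_v$, where $V_v$ contains the image of $\fl$, and this image is $\Hom(\Xi_v,\Cbb)$. Indeed, an element of $\fl$ gives a derivation divisible by $\pi$ exactly when it kills the homogeneous units.

The datum is large, so Proposition \ref{H1} and Lemma \ref{obtuse}(c) give $H^1(V_v)_{\gamma'}=0$. If $\mu_{\gamma'}$ has a pole of order $m\geq1$, then $\pi^m\mu_{\gamma'}$ is a cocycle modulo $\pi$, hence a coboundary modulo $\pi$. Subtracting a coboundary from $\mu_{\gamma'}$ thus lowers $m$. So $\mu_{\gamma'}$ can be chosen regular.
\end{pf}

Consider the exact sequence of $\fn^-$-modules $0\to V\to\Tcal(V)\to\fn\to0$. The image of $o_\gamma$ in $A_{-\gamma}\otimes H^2(\fn^-,\fn)$ is regular at all $v\in\Dcal(\alpha)$. It vanishes by Lemma \ref{degree}. So $o_\gamma$ comes from the $[L,L]$-invariant part of weight $\gamma$ in $H^2(\fn^-,\Cbb)$. By Kostant's theorem \cite{Ko}, this part has dimension at most one, and it is zero unless
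\begin{equation}\label{serre}
\gamma=\big(1-\pair{\beta'}{\beta}\big)\beta+\beta'\qquad\text{for distinct simple roots }\beta,\beta' .
\end{equation}
Suppose that $\gamma$ has this form. Then either $\pair{\gamma}{\alpha}\geq3$, or $\gamma=\alpha+\beta$ with $\beta\in\Sigma\cap S$ orthogonal to $\alpha$.

The class $o_\gamma$ is now that of a derivation $\Delta$ of degree $\gamma$, modulo $A_{-\gamma}\otimes V_0$ for some subspace $V_0$ of $\Hom(\Xi,\Cbb)$. For each $v\in\Dcal$ we can choose $\Delta$ regular at $v$. Indeed, the complex with values in $\fn$ has constant coefficients, so in it a regular coboundary is the coboundary of a regular cochain.

\subsubsection{Case where $\pair{\gamma}{\alpha}\geq3$}

The restriction of $\Delta$ to $A_0$ does not depend on the representative. If $\alpha$ is vertical, its values are regular at $v^\pm$, so it is zero. If $\alpha$ is horizontal, it equals $gD_\alpha$ for some $g\in A_{\alpha-\gamma}$. A regular derivation lowers valuations by at most one, whereas $v_x(D_\alpha s/s)=-1$. So $g$ is regular at all $v_x$, and $g=0$ by Lemma \ref{degree}.

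Hence $\Delta\in A_{-\gamma}\otimes\Hom(\Xi,\Cbb)$. Let $\chi\in\Xi\otimes\Cbb$ be annihilated by $V_0$. The element $\Delta(\chi)$ of $A_{-\gamma}$ does not depend on the representative. If $\alpha$ is horizontal, it is regular at all $v_x$, because $\Xi_{v_x}$ has finite index. If $\alpha$ is vertical, its valuations at $v^\pm$ are at least $-1$, while their sum would be at most $-3$. In both cases it is zero. Thus $o_\gamma=0$.

\subsubsection{Case of two orthogonal roots}

Here $o_\gamma$ is the class of $\Delta=[D_\alpha,D_\beta]$, for any choice of model pairs.

Let both roots be vertical. Then $D_\alpha=\varphi v$ and $D_\beta=\varphi'v'$, where we may choose $v\in\Dcal(\alpha)$ and $v'\in\Dcal(\beta)$ freely. We find
$$\Delta=\varphi\varphi'\big(v'(\alpha)v-v(\beta)v'\big).$$
If we can take $v=v'$, this is zero. If not, (D2) and (D4) give $v(\beta)=v'(\alpha)=0$, and it is zero again.

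Let $\alpha$ be horizontal and $\beta$ vertical, with $D_\beta=\varphi'v'$. As above $v'(\alpha)=0$. By (D4) and Lemma \ref{degree}, $\varphi'$ is a unit at all $v_x\in\Dcal(\alpha)$. The element $D_\alpha\varphi'/\varphi'$ is unchanged by \eqref{gauge}, so it is regular at all $v_x$, hence zero. Thus $\Delta=0$.

Let both roots be horizontal. As in 3.2.1, we have $\Delta=gD_\alpha$ on $A_0$ with $g$ regular at all $v_x$, and it suffices to prove $g=0$. The weight of $g$ is orthogonal to $\alpha$. By Lemma \ref{degree}, it is enough to find one $x$ with $v_x(g)>0$.

Since $\alpha^\vee$ and $\beta^\vee$ are not proportional on $\Xi$, there is a point $x$ where the valuations $v_x$ of $\alpha$ and $v'_x$ of $\beta$ differ. Put $m=-v_x(\omega_\beta)$ and $m'=-v_x'(\omega_\alpha)$. These integers are nonnegative by (D4), and by symmetry we may assume $m\geq m'$. Choose pairs regular at $v_x$ and $v'_x$ respectively, and a local parameter $s$. With $\varphi=D_\alpha s/s$ and $\varphi'=D_\beta s/s$, we have
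$$g=\varphi'\left(\frac{D_\alpha\varphi'/\varphi'}{\varphi}-\frac{D_\beta\varphi/\varphi}{\varphi'}\right).$$
Here $v_x(\varphi')=m$. By Lemma \ref{gauges}(b), the function in parentheses is regular at $x$, with value $m/h_x-m'/h'_x$. So $v_x(g)>0$, both when $m>0$ and when $m=m'=0$.

\subsection{Other cases}

We now suppose that $(\gamma,\beta)\leq0$ for all $\beta\in\Sigma\cap S$, and that $H^2(V)_\gamma\neq0$. Choose a node $\alpha$ of $\gamma$ with $(\gamma,\alpha)>0$; thus $\alpha\notin\Sigma$. Let $\Sigma_\gamma$ be the set of elements of $\Sigma$ that occur in $\gamma$. The class $o_\gamma$ depends only on the datum obtained by replacing $\Sigma$ with $\Sigma_\gamma$. Its vanishing can be checked after a finite extension of $A_0$.

\begin{lem}\label{H2}
(a) Modulo $\Zbb(S^p\cup\{\alpha\})$, the weight $\gamma$ is congruent to zero, to a simple root, to an element of the table, or to a weight of the form \eqref{serre}. In particular it has at most three nodes.

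(b) If $\Sigma_\gamma$ contains a simple root, then an element of $\Sigma_\gamma$ whose only node is $\alpha$ equals $2\alpha$.

(c) The weight $\gamma$ is not $\alpha_1+2\alpha_2+2m\alpha_3$, with $m\geq2$, in a subdiagram $B_3$ all of whose vertices are nodes.
\end{lem}

\begin{pf}
Let $M$ be the Levi subgroup attached to $S^p\cup\{\alpha\}$. Write $\fn=\fn_M\oplus\fu$ and $\fn^-=\fn_M^-\oplus\fu^-$ accordingly. We have an exact sequence of $\fn^-$-modules
$$0\longrightarrow\Tcal_M\longrightarrow\Tcal(V)\longrightarrow\fu\longrightarrow0,\qquad\Tcal_M=V\oplus\fn_M .$$
The algebra $\fu^-$ acts trivially on $\Tcal_M$, and $\fu$ is an $M$-module. By the Hochschild--Serre spectral sequence, one of the spaces
\begin{equation}\label{HS}
H^i\big(\fn_M^-,\,H^{2-i}(\fu^-,\Cbb)\otimes\Tcal_M\big),\qquad H^i\big(\fn^-_M,\,H^{2-i}(\fu^-,\fu)\big)
\end{equation}
has a nonzero $[L,L]$-invariant element of weight $\gamma$.

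Let $Y$ be the flag variety of $M$ with tangent space $\fn_M$. The character $\gamma$ defines an ample line bundle $\Lcal$ on $Y$. For an $M$-module $W$, the invariant part of weight $\gamma$ in $H^i(\fn_M^-,W)$ is $(W\otimes H^i(Y,\Lcal^{-1}))^M$. It vanishes for $i<\dim Y$. With coefficients $W\otimes\Tcal_M$, the same formula holds with $\Lcal^{-1}$ replaced by an extension of $T_Y\otimes\Lcal^{-1}$ by $V\otimes\Lcal^{-1}$.

(a) For the first space in \eqref{HS}, the congruence follows from Kostant's theorem. For the second we must have $i=\dim Y$. If $i=2$, then $\gamma$ is congruent to a weight of $H^0(\fu^-,\fu)=(\fu^-/[\fu^-,\fu^-])^*$, hence to a simple root.

If $i=1$, then $\fn_M^-=\Cbb f_\alpha$. For an $\mathfrak{sl}_2$-module, $H^1(\Cbb f_\alpha,\cdot)$ in weight $\gamma$ is isomorphic to $H^0(\Cbb f_\alpha,\cdot)$ in weight $\gamma'=s_\alpha\gamma+\alpha$. Hence $H^1(\fn^-,\fu)$ has a nonzero invariant element of weight $\gamma'$. We use the exact sequence again, this time with $V=\fl/[\fl,\fl]$. Either $H^1(V)_{\gamma'}\neq0$, or $\gamma'$ is a weight of $H^2(\fn^-,\Tcal_M)$. We conclude by Proposition \ref{H1} or by Kostant's theorem.

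(b) Let $\beta\in\Sigma_\gamma\cap S$, and suppose that $\alpha$ is the only node of an element of rows 5 to 10. Then $Y$ has dimension at least $3$ and is not a projective space. So only the first space in \eqref{HS} can contribute. We have $i\neq2$, since $\beta$ is a node of $\gamma$.

By Wahl's theorem \cite{Wa}, a projective manifold with $H^0(Y,T_Y\otimes\Lcal^{-1})\neq0$ for an ample $\Lcal$ is a projective space. So $i\neq0$. Thus $i=1$, and $\gamma$ is congruent to $\beta$.

By \cite[\S3.2.2]{Ja}, a simple group not of type $A_1$ acts trivially on $H^1(Y,T_Y\otimes\Lcal^{-1})$, for each of its flag varieties $Y$ and each ample $\Lcal$. So the simple factor of $M$ containing $\alpha$ acts trivially on the simple $M$-module generated by $f_\beta$. Then $\beta$ is orthogonal to $\alpha$, as well as to $S^p$. This gives $(\gamma,\beta)>0$, a contradiction.

(c) We may take $\alpha=\alpha_3$. The weights of $H^2(\fn^-,\Tcal_M)$ supported on this subdiagram are of the form \eqref{serre}, possibly increased by $\alpha_3$, and $\gamma$ is not one of them. So $H^1(\fn^-,\fu)$ is nonzero in weight $\gamma'=\alpha_1+2\alpha_2+(5-2m)\alpha_3$. Hence $m=2$.

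Write $f_i$ for $f_{\alpha_i}$. A cocycle $c$ of weight $\gamma'$ kills $f_1$ and $f_3$. It is determined by $c(f_2)$, a multiple of $e_{\alpha_1+\alpha_2+\alpha_3}$. The relation $[f_2,[f_2,f_3]]=0$ gives $-2[f_2,[f_3,c(f_2)]]=0$ in $\fg_{\alpha_1}$. So $c=0$, a contradiction.
\end{pf}

\subsubsection{Case where $\Sigma_\gamma$ has no horizontal root}

The set $\Sigma_\gamma$ is linearly independent. So after a finite extension of $A_0$ we can write $A=A_0\otimes\Cbb[\Xi]$, with all the $\omega_\sigma$, $\sigma\in\Sigma_\gamma$, in $\Cbb[\Xi]$. Proposition \ref{spherical} gives an adapted solution over $\Cbb[\Xi]$. Its $A_0$-linear extension is an adapted solution over $A$. Hence $o_\gamma=0$.

\subsubsection{Case where $\Sigma_\gamma$ has two simple roots}

We show that this case does not occur. The nodes of $\gamma$ are $\alpha$ and the two simple roots $\beta,\beta'$. Both are orthogonal to $S^p$. By Lemma \ref{H2}(a), we may assume that $\beta$ has coefficient $1$ in $\gamma$, and that $\beta'$ has coefficient $1$ or $1-\langle\beta,\beta'^\vee\rangle$.

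Suppose that some $\sigma\in\Sigma_\gamma\setminus S$ has a node other than $\alpha$. This node has coefficient at least $2$ in $\gamma$. So it is $\beta'$, and $\beta$ is adjacent to $\beta'$. By Lemma \ref{obtuse}(b), $\beta'$ is not a positive node of $\sigma$. Hence $\sigma$ is in row 4 or 7, we have $(\sigma,\beta')=0$, and the bond between $\beta$ and $\beta'$ is simple. An element with only node $\alpha$ has positive scalar product with $\sigma$, so it is not in $\Sigma$. Therefore $\gamma=\beta+\beta'+\sigma$, and $(\gamma,\beta')>0$, a contradiction.

By Lemma \ref{H2}(b), we are left with $\Sigma_\gamma=\{\beta,\beta',2\alpha\}$. The support of $\gamma$ is connected, because $(\gamma,\beta)$ and $(\gamma,\beta')$ are nonpositive. By the parity condition in (D1), it has type $B_3$ with $\alpha=\alpha_3$. The same two inequalities then give $\gamma=\alpha_1+2\alpha_2+2m\alpha_3$ with $m\geq2$. This contradicts Lemma \ref{H2}(c).

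\subsubsection{Case where the only simple root of $\Sigma_\gamma$ is horizontal}

Denote this root by $\beta$.

\begin{lem}\label{forms}
At most one $\tau\in\Sigma_\gamma\setminus\{\beta\}$ is not orthogonal to $\beta$. It satisfies $-\pair{\tau}{\beta}\leq3$. If equality holds, its multiplicity in $\gamma$ is at most $3$.
\end{lem}

\begin{pf}
Let $\tau$ be such an element. If $\beta$ is one of its nodes, then $\tau$ is in row 11 and $\pair{\tau}{\beta}=-1$. Any other such element would be in row 1 or 2 and would contain the long node of $\tau$, which contradicts Lemma \ref{obtuse}(b). So we may assume that the nodes of all such elements lie among $\alpha$ and the possible third node $\alpha'$ of $\gamma$.

Suppose there are two of them, $\tau_1$ and $\tau_2$. Their sets of nodes differ, so we may assume that $\tau_2$ has a single node $\eta$. It is adjacent to $\beta$.

If $\tau_1$ has two nodes, then $\eta$ is its nonpositive node, and the support of $\tau_1$ has a multiple bond. So the bond between $\eta$ and $\beta$ is simple, and parity excludes $\tau_2=2\eta$. The only other possibility is that $\tau_2$ is in row 6 and $\tau_1$ has support $B_4$. But the short end of a subdiagram $B_4$ has no further neighbor.

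If $\tau_1$ has a single node, one of the two elements is $2\alpha$, by Lemma \ref{H2}(b). Then $\beta$ is joined to $\alpha$ by a double bond. So it is joined to $\alpha'$ by a simple bond, and $J_{\alpha'}$ has type $A$ with end vertex $\alpha'$. The other element is thus $2\alpha'$, which contradicts parity.

Finally we go through the table, using the conditions of (D1) for rows 1 and 2. We find $-\pair{\tau}{\beta}\leq2$, with two exceptions where the value is $3$:
$$C_3:\ \beta=\alpha_2,\ \tau=\alpha_1+\alpha_3;\qquad F_4:\ \beta=\alpha_4,\ \tau=\alpha_1+2\alpha_2+3\alpha_3 .$$
In both cases $\tau$ has a node other than $\alpha$; for $F_4$ this is Lemma \ref{H2}(b). By Lemma \ref{H2}(a), the coefficient of this node in $\gamma$ is at most $3$.
\end{pf}

We pull the datum back to the Galois covering $\Pbb^1\to C$ attached to $\beta$. By their construction, model pairs pull back to model pairs. So we may assume that all $h_x$ equal $1$. By (D3) and (D4), each $\omega_\sigma^{-1}$ with $\sigma\neq\beta$ then has an effective divisor $\sum v_x(\omega_\sigma^{-1})\,x$ of degree $-\pair{\sigma}{\beta}$.

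Suppose first that these divisors are supported in two points, say $0$ and $\infty$ for a coordinate $s$. Call \emph{monomials} the homogeneous elements that are units at all other $v_x$. Modulo constants they form a lattice $\Xi'$, which is an extension of $\Xi$ by $\Zbb$. They span a subalgebra $A'$, of which $A$ is a localization. Write $\omega_\beta=a\,ds/s$. Then $a$ and the other $\omega_\sigma$ are monomials, and their weights are independent. So there is a linear form on $\Xi'$ that vanishes on all of them but not on $s$.

This form embeds $\Xi'$ in the character group of $T\times\Cbb^*$. We get a datum over a point for $G\times\Cbb^*$, in which $\beta$ is vertical, with element $a$ and valuations $v_0,v_\infty$. Proposition \ref{spherical} gives an adapted solution over $A'$, which extends to $A$. The pair of $\beta$ can be made regular at $v_0$ or at $v_\infty$, and it is regular at every other $v_x$. By Lemma \ref{gauges}(d), it is a model pair for the horizontal root $\beta$. Condition (A3) is empty here. So the solution is adapted over $A$, and $o_\gamma=0$.

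By Lemma \ref{forms}, there remains the case where one element $\psi=\omega_\tau^{-1}$ has a divisor of degree $3$, and the other divisors are zero. The elements of $A_{-\tau}$ with effective divisor form, together with zero, the space of binary cubics. Replacing $\psi$ by any nonzero cubic gives another datum, to which the induction hypothesis applies.

Fix the pair of $\beta$, the cocycles $c_\sigma$, and a linear section of $d$ over its image, and solve \eqref{MC} degree by degree. Then $o_\gamma$ is a homogeneous polynomial in $\psi$. Its degree is the multiplicity of $\tau$ in $\gamma$, which is at most $3$. By the previous case, it vanishes whenever $\psi$ has a multiple root. The discriminant is irreducible of degree $4$, so $o_\gamma=0$ for all $\psi$.

This completes the proof of Proposition \ref{flat}.

\subsection{Proof of Theorem \ref{main}}

Injectivity was proved in Section 2. Given a datum, we must integrate the solution given by Proposition \ref{flat} to an action of $G$.

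Suppose first that the datum is large, and let $\mathcal K$ be the fraction field of $\Acal$. Choose a nonzero $g\in A_\lambda$, with $\lambda$ positive on the coroots of $S\setminus S^p$. The elements $\xi g/g$ define a $U_P$-equivariant map to $\lambda+\fp^\perp\simeq U_P$. So $\mathcal K$ is generated by $A$ and $\fg A$.

Let $\beta\in S\setminus S^p$. The elements $z\in\mathcal K$ for which $\exp(tf_\beta)z$ is rational in $t$ form a subfield. It is stable under $\fg$, because $\operatorname{ad}f_\beta$ is nilpotent. If $\beta\in\Sigma$, it contains $A$ by Lemma \ref{rankone}(d). If $\beta\notin\Sigma$, the pair of $\beta$ is $(0,\Phi)$ with $\Phi=0$ unless $2\beta\in\Sigma$, and the subfield contains $A$ by \eqref{flow} and (D1). So it is all of $\mathcal K$.

Thus $P$ and the negative simple root subgroups act birationally, and they normalize the action of $\fg$ through the adjoint representation. By conjugation, every root subgroup acts birationally. The product of the negative root subgroups and $B$ is open in $G$. Composing their actions gives a rational map $G\times X\dashrightarrow X$ on a model $X$ of $\mathcal K$. Its Taylor expansion at the generic point of $\{1\}\times X$ is the formal action integrating $\rho$, so it is a birational action. By Weil's regularization theorem \cite{We}, we may choose $X$ so that the action is regular.

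By construction $A(X)=A$. The general $B$-orbits are $P$-stable, and the general orbits of the unipotent radical of $B$ have dimension $\dim U_P$. Hence $S^p(X)=S^p$. An adapted solution is reduced, and $\Sigma$ is its set of indecomposable degrees. So the datum of $X$ is the given one.

For an arbitrary datum, apply this to the large datum of Lemma \ref{large}, and take the invariants of $(\Cbb^*)^N$ in the function field. The kernel of $G'\to G$ acts trivially on this subfield, and the solution restricts to an adapted solution. This proves surjectivity.

Finally, $\Cbb(X)^G$ is the common kernel in $A_0$ of the derivations $D_\alpha$. It equals $\Cbb$ if there is a horizontal root, and $A_0$ otherwise. By Rosenlicht's theorem, this gives the criterion for a dense orbit. Two homogeneous spaces are equivariantly birational exactly when their stabilizers are conjugate, so the last assertion follows. \hfill$\Box$

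\begin{thebibliography}{ACF}

\bibitem[Ak]{Ak} D. Akhiezer, \emph{Equivariant completions of homogeneous algebraic varieties by homogeneous divisors}, Ann. Global Anal. Geom. 1 (1983), 49--78.

\bibitem[AB]{AB} V. Alexeev, M. Brion, \emph{Moduli of affine schemes with reductive group action}, J. Algebraic Geom. 14 (2005), 83--117.

\bibitem[AC]{AC} I. Arzhantsev, O. Chuvashova, \emph{Classification of affine homogeneous spaces of complexity one}, Sb. Math. 195 (2004), 765--782.

\bibitem[ACF]{ACF} R. Avdeev, S. Cupit-Foutou, \emph{New and old results on spherical varieties via moduli theory}, Adv. Math. 328 (2018), 1299--1352.

\bibitem[Bou]{Bou} N. Bourbaki, \emph{Groupes et alg\`ebres de Lie}, Chapitres 4, 5 et 6, Hermann, 1968.

\bibitem[BP]{BP} P. Bravi, G. Pezzini, \emph{Primitive wonderful varieties}, Math. Z. 282 (2016), 1067--1096.

\bibitem[Br]{Br} M. Brion, \emph{Vers une g\'en\'eralisation des espaces sym\'etriques}, J. Algebra 134 (1990), 115--143.

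\bibitem[BLV]{BLV} M. Brion, D. Luna, Th. Vust, \emph{Espaces homog\`enes sph\'eriques}, Invent. Math. 84 (1986), 617--632.

\bibitem[CF]{CF} S. Cupit-Foutou, \emph{Wonderful varieties: a geometrical realization}, arXiv:0907.2852.

\bibitem[Ja]{Ja} S. Jansou, \emph{D\'eformations des c\^ones de vecteurs primitifs}, Math. Ann. 338 (2007), 627--667. Section numbers refer to the 2005 preprint.

\bibitem[Kn1]{Kn1} F. Knop, \emph{The asymptotic behavior of invariant collective motion}, Invent. Math. 116 (1994), 309--328.

\bibitem[Kn2]{Kn2} F. Knop, \emph{Automorphisms, root systems, and compactifications of homogeneous varieties}, J. Amer. Math. Soc. 9 (1996), 153--174.

\bibitem[Ko]{Ko} B. Kostant, \emph{Lie algebra cohomology and the generalized Borel--Weil theorem}, Ann. of Math. 74 (1961), 329--387.

\bibitem[La]{La} K. Langlois, \emph{On the classification of normal $G$-varieties with spherical orbits}, Ann. Fac. Sci. Toulouse Math. 29 (2020), 271--334.

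\bibitem[Lo]{Lo} I. Losev, \emph{Uniqueness property for spherical homogeneous spaces}, Duke Math. J. 147 (2009), 315--343.

\bibitem[Lu]{Lu} D. Luna, \emph{Vari\'et\'es sph\'eriques de type $A$}, Publ. Math. IH\'ES 94 (2001), 161--226.

\bibitem[LV]{LV} D. Luna, Th. Vust, \emph{Plongements d'espaces homog\`enes}, Comment. Math. Helv. 58 (1983), 186--245.

\bibitem[Pa]{Pa} D. Panyushev, \emph{Complexity of quasiaffine homogeneous varieties, $t$-decompositions, and affine homogeneous spaces of complexity $1$}, Adv. Soviet Math. 8 (1992), 151--166.

\bibitem[Ti1]{Ti1} D. Timashev, \emph{Classification of $G$-varieties of complexity $1$}, Izv. Math. 61 (1997), 363--397.

\bibitem[Ti2]{Ti2} D. Timashev, \emph{Homogeneous spaces and equivariant embeddings}, Encyclopaedia Math. Sci. 138, Springer, 2011.

\bibitem[Wa]{Wa} J. Wahl, \emph{A cohomological characterization of $\Pbb^n$}, Invent. Math. 72 (1983), 315--322.

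\bibitem[We]{We} A. Weil, \emph{On algebraic groups of transformations}, Amer. J. Math. 77 (1955), 355--391.

\end{thebibliography}

\end{document}
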